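\documentclass[10pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amssymb,mathtools,hyperref}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Conj}[Thm]{Conjecture}
\newtheorem{Lem}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\newtheorem{Not}[Thm]{Notation}

\newcommand{\wt}{\mathrm{wt}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\Ass}{\mathrm{Ass}}
\newcommand{\Lie}{\mathrm{Lie}}
\newcommand{\dd}{\mathrm{d}}

\begin{document}

\title{Almost every multiple zeta value with $d$ blocks is transcendental}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
All multiple zeta values are expected to be transcendental, but the only known examples are rational multiples of powers of $\pi$. We prove that, for each $d$, almost all multiple zeta values with $d$ alternating blocks are transcendental, and almost all tuples of them are linearly independent over $\Qbar$. This covers $\zeta(\{2\}^a,3,\{2\}^b)$, every level of the Hoffman basis, and the values in the cyclic insertion conjecture. By a second method we prove that, in every depth, asymptotically at least $3/8$ of the multiple zeta values are transcendental.
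\end{abstract}

\maketitle

\section{Introduction}

In \cite{Ch15}, Charlton proves the following for a family of multiple zeta values found numerically by Borwein, Bradley and Broadhurst \cite{BBB}:
\[
 \zeta(\{\,\{2\}^m,1,\{2\}^m,3\}^n,\{2\}^m)\in\pi^{4n+2m(2n+1)}\Q\,.
\]
By Lindemann's theorem these numbers are transcendental for $(m,n)\neq(0,0)$. To our knowledge, no individual multiple zeta value has been proved transcendental except by evaluating it in this form.

A multiple zeta value (MZV) is a sum
\[
 \zeta(k_1,\ldots,k_r)\coloneqq\sum_{0<m_1<\cdots<m_r}m_1^{-k_1}\cdots m_r^{-k_r}
 \qquad(r\geq1,\ k_i\geq1,\ k_r\geq2)\,.
\]
Its depth is $r$ and its weight is $\wt=k_1+\cdots+k_r$. The symbol $\{2\}^b$ stands for $b$ consecutive arguments equal to $2$. When we count MZVs, we count their argument strings.

\begin{Conj}[Folklore]
Every MZV is transcendental. Moreover $1$ and any MZVs of pairwise distinct weights are linearly independent over $\Qbar$.
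\end{Conj}

The proof in \cite{Ch15} rests on a decomposition which Charlton extended to all MZVs in \cite{Ch21}. The \emph{binary word} of $\zeta(k_1,\ldots,k_r)$ is $0\,10^{k_1-1}\cdots10^{k_r-1}\,1$. Putting a \emph{break} between every two equal neighbouring letters cuts this word into alternating \emph{blocks}. For instance $\zeta(2,3,1,2)$ has three blocks, $01010\mid01\mid101$. Brown observed that the number of blocks induces the coradical filtration on motivic MZVs, see \cite{Kei}.

For $u=(u_1,\ldots,u_{d-1})\in\{1,3\}^{d-1}$, put
\[
 Z_u(b_1,\ldots,b_d)\coloneqq\zeta(\{2\}^{b_1},u_1,\{2\}^{b_2},u_2,\ldots,u_{d-1},\{2\}^{b_d})\,.
\]
These MZVs have $d$ blocks. The number of all MZVs with $d$ blocks and weight at most $N$ is asymptotic to $N^d/(2\cdot d!)$, and each of the $2^{d-1}$ families $Z_u$ accounts asymptotically for a proportion $2^{1-d}$ of them. The choice $u=(3,\ldots,3)$ gives the elements of level $d-1$ in the Hoffman basis \cite{Br}. The choice $u=(1,3,\ldots,1,3)$ gives the values in the cyclic insertion conjecture of \cite{BBBL}, which is now a theorem:

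\begin{Thm}[Hirose--Sato, \cite{HS22}]
For $u=(1,3,\ldots,1,3)$, the sum of $Z_u$ over the $d$ cyclic shifts of $(b_1,\ldots,b_d)$ equals $\pi^\wt/(\wt+1)!$.
\end{Thm}

So a proportion of at least $1/d$ of this family is transcendental. In the same way, Hoffman's formula for symmetric sums \cite{Ho92} shows that a proportion of at least $1/d!$ of the values $\zeta(2k_1,\ldots,2k_d)$ is transcendental.

In odd weight no such evaluations are expected. For the odd zeta values there are irrationality theorems, such as \cite{Ap,BR,Fa}, but no transcendence theorems. Zlobin \cite{Zl} noticed that relations between MZVs of different weights, with coefficients in $\Q[\pi^2]$, can be played off against the transcendence of $\pi$. Seki recently combined this idea with Zagier's evaluation \cite{Za} of $\zeta(\{2\}^a,3,\{2\}^b)$:

\begin{Thm}[Seki, \cite{Se}]
At least four of the nine numbers $\zeta(\{2\}^a,3,\{2\}^b)$ of weights $9$ and $11$ are transcendental.
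\end{Thm}

His argument gives just under half of these values in any two consecutive odd weights, provided that certain linear forms in MZVs are non-zero. He verifies this condition up to the weights above. This is the closest earlier work to ours.\medskip

Our main result is:

\begin{Thm}[Fixed Number of Blocks]\label{thm:blocks}
For each $d\geq2$ there is a constant $C_d$ with the following property. Let $K\subset\CC$ be a field over which $\pi$ is transcendental, and let $E\subset\CC$ be a $K$-vector space of finite dimension $\kappa\geq1$. Then for $N\geq16$, at most
\[
 C_d\,\kappa^2N^d\Big(\frac{\log\log N}{\log N}\Big)^{1/d}
\]
of the MZVs with $d$ blocks and weight at most $N$ lie in $E$.
\end{Thm}

With $K=\Qbar$, this gives both parts of the conjecture outside a set of density zero.

\begin{Cor}\label{cor:main}
Fix $d\geq2$, and order the MZVs with $d$ blocks by weight. Almost all of them are transcendental. For each $n$, almost all $n$-tuples of them, together with $1$, are linearly independent over $\Qbar$. The same holds within each family $Z_u$.
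\end{Cor}

For example, almost all the numbers $\zeta(\{2\}^a,3,\{2\}^b)$ are transcendental. These have odd weight, as do all MZVs with an even number of blocks.

By a different argument we also obtain a result for fixed depth, with a proportion that does not decay as the depth grows.

\begin{Thm}[Fixed Depth]\label{thm:depth}
Fix $d\geq1$. As $N\to\infty$, the proportion of transcendental numbers among the MZVs of depth $d$ and weight at most $N$ is at least
\[
 1-\sum_{j=0}^d\frac{(-1/2)^j}{j!}-o(1)\;\geq\;\frac38-o(1)\,.
\]
Among those whose arguments are all even, it is at least $1-\sum_{j=0}^d(-1)^j/j!-o(1)$.
\end{Thm}

For large $d$ these bounds approach $1-e^{-1/2}=0.393\ldots$ and $1-e^{-1}=0.632\ldots$.

Both theorems are unconditional, and Lindemann's theorem is their only Diophantine input. They do not identify any individual transcendental MZV, and they say nothing about the quotients by $\pi^\wt$. Since $d$ is fixed, they also leave open the proportion of transcendental numbers among all $2^{N-2}$ MZVs of weight $N$.

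\section{Multiple Zeta Values as Moments}

We first check that the families $Z_u$ contain nearly all MZVs with $d$ blocks.

\begin{Lem}\label{lem:families}
Let $u\in\{1,3\}^{d-1}$ and $b_1,\ldots,b_d\geq1$. Then $Z_u(b_1,\ldots,b_d)$ has $d$ blocks, of lengths $2b_i+c_i$, where $c_i\in\{1,2,3\}$ depends only on $u$ and $i$. Its $j$-th break is $1\mid1$ if $u_j=1$, and $0\mid0$ if $u_j=3$. Every MZV with $d$ blocks, all of length at least $4$, has this form.
\end{Lem}

\begin{proof}
An argument $1$ contributes $1\mid{}$ to the binary word, and an argument $3$ contributes $10\mid0$. So the $i$-th block is $x(10)^{b_i}y$. Here $x$ is $0$ if $i=1$ or $u_{i-1}=3$, and is empty otherwise, while $y$ is $1$ if $i=d$ or $u_i=1$, and is $10$ otherwise. Conversely, an alternating word of length at least $4$ has exactly one of these four shapes, with $b_i\geq1$, and the shape is determined by its first and last letters.
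\end{proof}

Let $\Delta\coloneqq\{t\in\R^d: t_i>0,\ t_1+\cdots+t_d=1\}$, with the measure $\dd t=\dd t_1\cdots\dd t_{d-1}$. The next formula is a real form of Theorem 5 of Hirose and Sato \cite{HS26}. For $\zeta(\{2\}^a,3,\{2\}^b)$ it is due to Lai, Lupu and Orr \cite{LLO}. We include a short proof, which uses central binomial coefficients as theirs does.

\begin{Prop}[Hirose--Sato]\label{prop:integral}
Suppose that an MZV has blocks of lengths $\ell_1,\ldots,\ell_d$, with $d\geq 2$. Put $w_j(s)=\cot(\pi s/2)$ if its $j$-th break is $0\mid0$, and $w_j(s)=\tan(\pi s/2)$ if it is $1\mid1$. Then the MZV equals
\[
 \pi^\wt\int_\Delta\ \prod_{i=1}^d\frac{t_i^{\ell_i-1}}{(\ell_i-1)!}\ \prod_{j=1}^{d-1}w_j(t_1+\cdots+t_j)\,\dd t\,.
\]
\end{Prop}

\begin{proof}
Write the binary word as $\varepsilon_0\varepsilon_1\cdots\varepsilon_{\wt+1}$. It begins and ends with $01$. For $0<x<1$ define $L_0=F_0=1$ and
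\[
 L_n(x)=\int_0^x\frac{L_{n-1}(y)\,\dd y}{|y-\varepsilon_n|}\,,\qquad
 F_n(x)=\int_0^x\frac{F_{n-1}(y)\,\dd y}{\sqrt{|y-\varepsilon_{n-1}|\,|y-\varepsilon_n|}}\,.
\]
For $n\geq1$, $L_n$ is a power series with non-negative coefficients and no constant term. The MZV is the sum $L_\wt(1)$ of the coefficients of $L_\wt$.

Put $\gamma_m=4^m/\binom{2m}{m}$, and let $T$ be the operator on power series given by $x^m\mapsto\gamma_mx^m$. It preserves the radius of convergence. For $\varepsilon\in\{0,1\}$ and a series $L$ without constant term, we have
\[
 \frac{\dd}{\dd x}\Big(\sqrt{|x-\varepsilon|/x}\;\,TL\Big)=\frac{T\big(|x-\varepsilon|\,L'\big)}{\sqrt{x\,|x-\varepsilon|}}\,.
\]
It suffices to check this for $L=x^m$. The case $\varepsilon=0$ is immediate, and the case $\varepsilon=1$ reduces to $(m-\frac12)\gamma_m=m\gamma_{m-1}$. By induction on $n$ it follows that $F_n=\sqrt{|x-\varepsilon_n|/x}\;TL_n$, since for $n\geq 1$ both sides vanish at $0$ and have the same derivative. In particular $F_\wt=TL_\wt$. As $\int_0^1x^m(x(1-x))^{-1/2}\,\dd x=\pi/\gamma_m$, monotone convergence gives
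\[
 F_{\wt+1}(1)=\pi L_\wt(1)\,.
\]

The left side is an iterated integral of $\wt+1$ forms, one for each pair of neighbouring letters. Substitute $x=\sin^2(\pi s/2)$. A pair of distinct letters gives the form $\pi\,\dd s$, and the $j$-th break gives $\pi w_j(s)\,\dd s$. Write the variable at the $j$-th break as $t_1+\cdots+t_j$. Integrating the $\ell_i-1$ forms $\dd s$ inside the $i$-th block gives $t_i^{\ell_i-1}/(\ell_i-1)!$, and the formula follows.
\end{proof}

For $a\in\Z_{\geq0}^d$ we write $|a|=a_1+\cdots+a_d$ and $t^{2a}=t_1^{2a_1}\cdots t_d^{2a_d}$. We will only need the following consequence.

\begin{Cor}\label{cor:moments}
For each $u\in\{1,3\}^{d-1}$ there are an integer $n_u$ and a continuous function $g$ on $\Delta$, with
\begin{equation}\label{eqn:g}
 (t_1\cdots t_d)^6\leq g(t)\leq1\,,
\end{equation}
such that for every $a\in\Z_{\geq0}^d$ the MZV $Z_u(a_1+1,\ldots,a_d+1)$ is a positive rational multiple of
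\[
 \pi^{n_u+2|a|}\int_\Delta t^{2a}g(t)\,\dd t\,.
\]
\end{Cor}

\begin{proof}
Take $n_u=2d+\sum u_j$ and $g=\prod_it_i^{c_i+1}\prod_jw_j(s_j)$, where $s_j=t_1+\cdots+t_j$. For $0<s<1$ we have $s\leq\sin(\pi s/2)\leq1$ and $1-s\leq\cos(\pi s/2)\leq1$. Since $s_j\geq t_j$ and $1-s_j\geq t_{j+1}$, the factor $w_j(s_j)$ lies between $t_jt_{j+1}$ and its reciprocal. So $\prod_jw_j(s_j)$ lies between $(t_1\cdots t_d)^2$ and its reciprocal. Now \eqref{eqn:g} follows from $2\leq c_i+1\leq4$.
\end{proof}

\section{Fixed Number of Blocks}

In this section we prove Theorem \ref{thm:blocks}. Fix $d\geq2$ and a function $g$ satisfying \eqref{eqn:g}, and put
\[
 h(a)\coloneqq\int_\Delta t^{2a}g(t)\,\dd t\,,\qquad H(a)\coloneqq\pi^{2|a|}h(a)\,.
\]
All implied constants in this section depend only on $d$.

\begin{Prop}\label{prop:count}
Let $K$, $E$ and $\kappa$ be as in Theorem \ref{thm:blocks}. For $N\geq16$, the number of $a\in\{0,\ldots,N-1\}^d$ with $H(a)\in E$ is
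\[
 O\big(\kappa^2N^d(\log\log N/\log N)^{1/d}\big)\,.
\]
\end{Prop}

\begin{proof}[Strategy of Proof]\let\qed\relax
A box of side $R$ contains $R^d$ exponents. The corresponding monomials span only $O(R^{d-1})$ dimensions on $\Delta$. So any sizeable set of values $H(a)$ in the box satisfies a linear relation over $\Q[\pi^2]$. If these values are all algebraic, then the part of the relation in each weight must vanish separately.

To rule this out we use the actual sizes of the values. The measure $t^{2a}g\,\dd t$ concentrates at $a/|a|$. So the part in one weight can vanish only if a certain homogeneous polynomial is very small at $a/|a|$. This polynomial comes from a finite list depending only on $R$, and so this happens for few boxes.
\end{proof}

For example, when $d=2$ we have $1-2(t_1^2+t_2^2)+(t_1^2-t_2^2)^2=0$ on $\Delta$. By Proposition \ref{prop:integral}, the numbers $f_{a,b}=(2a+2)!\,(2b+1)!\,\zeta(\{2\}^a,3,\{2\}^b)$ therefore satisfy
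\[
 \pi^4f_{a,b}-2\pi^2(f_{a+1,b}+f_{a,b+1})+f_{a+2,b}-2f_{a+1,b+1}+f_{a,b+2}=0\,.
\]
Since $f_{a,b}\neq0$, one of these six numbers is transcendental. A set of small positive density can avoid this pattern, so we need a relation for every possible pattern.

\begin{Not}
For an integer $R\geq2$, put $B\coloneqq\{0,\ldots,R-1\}^d$ and $r\coloneqq(2dR)^{d-1}$. A \emph{pattern} is a subset of $B$ with $r+1$ elements.
\end{Not}

\begin{Lem}\label{lem:relation}
For each pattern $A$ there is a non-zero polynomial $P_A=\sum_{\beta\in A}c_\beta t^{2\beta}$, with rational coefficients, which vanishes on $\Delta$.
\end{Lem}

\begin{proof}
Substitute $t_d=1-t_1-\cdots-t_{d-1}$. Each $t^{2\beta}$ becomes a rational polynomial in $d-1$ variables of degree less than $2dR$. Such polynomials form a space of dimension at most $r$.
\end{proof}

For each pattern $A$, fix one such $P_A$. Let $Q_A$ be a non-zero homogeneous component of $P_A$, rescaled so that the largest absolute value of its coefficients is $1$.

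\begin{Def}
A point $a\in\Z_{\geq0}^d$ is \emph{good} if $\int_\Delta Q_A(t)\,t^{2a}g(t)\,\dd t\neq0$ for every pattern $A$. Otherwise it is \emph{bad}.
\end{Def}

This notion does not involve $K$ or $E$.

\begin{Lem}\label{lem:box}
If $a$ is good, then $H(a+\beta)\in E$ for at most $\kappa^2r$ elements $\beta\in B$.
\end{Lem}

\begin{proof}
Since $\pi$ is transcendental over $K$, the field $K(\pi)$ has a valuation which is trivial on $K$ and positive at $\pi$. By Chevalley's extension theorem it extends to a valuation $v$ on $\CC$, with values in an ordered abelian group. Non-zero elements with distinct valuations are linearly independent over $K$. So $V\coloneqq v(E\setminus\{0\})$ has at most $\kappa$ elements.

Let $G$ be the set of positive integers $j$ such that $2j\,v(\pi)$ is a difference of two elements of $V$. Then $|G|\leq\binom{\kappa}{2}$. Colour the integers $0,1,2,\ldots$ in turn, so that two integers whose difference lies in $G$ never have the same colour. This needs at most $|G|+1\leq\kappa^2$ colours.

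Suppose the lemma fails. Then there is a pattern $A$ such that $H(a+\beta)\in E$ for all $\beta\in A$, and all the integers $|\beta|$ with $\beta\in A$ have the same colour. With $c_\beta$ the coefficients of $P_A$, put
\[
 e_j\coloneqq\sum_{\beta\in A,\ |\beta|=j}c_\beta H(a+\beta)\in E\,.
\]
Then
\[
 \sum_j\pi^{-2j}e_j=\pi^{2|a|}\int_\Delta P_A(t)\,t^{2a}g(t)\,\dd t=0\,.
\]
Since $a$ is good, the $e_j$ corresponding to $Q_A$ is non-zero. By the choice of colouring, the non-zero terms $\pi^{-2j}e_j$ have pairwise distinct valuations. Their sum is therefore non-zero, a contradiction.
\end{proof}

It remains to show that bad points are rare. We write $\|\cdot\|$ for the $\ell^1$ norm on $\R^d$.

\begin{Lem}\label{lem:concentration}
Let $a\in\Z_{\geq0}^d$ with $M\coloneqq|a|\geq2$, and put $\tau=a/M$. Then
\[
 \int_\Delta\|t-\tau\|\,t^{2a}g(t)\,\dd t=O\big(M^{-1/3}h(a)\big)\,.
\]
\end{Lem}

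\begin{proof}
We use the conventions $0^0=1$ and $0\log0=0$. At a point $t=(1-1/M)\tau+y/M$ with $y\in\Delta$, we have
\[
 t^{2a}\geq(1-1/M)^{2M}\tau^{2a}\geq\tau^{2a}/16\quad\text{and}\quad g(t)\geq M^{-6d}(y_1\cdots y_d)^6\,.
\]
Integrating over these points shows that $\tau^{2a}=O(M^{7d}h(a))$.

Pinsker's inequality says that $\sum_i\tau_i\log(\tau_i/t_i)\geq\frac12\|t-\tau\|^2$ for $t\in\Delta$. Hence
\[
 t^{2a}g(t)\leq\tau^{2a}\exp(-M\|t-\tau\|^2)\,.
\]
So the region $\|t-\tau\|>M^{-1/3}$ contributes $O(M^{7d}\exp(-M^{1/3})\,h(a))$ to the integral. The rest of $\Delta$ contributes at most $M^{-1/3}h(a)$.
\end{proof}

The next lemma is a discrete form of a standard estimate for the set where a polynomial is small.

\begin{Lem}\label{lem:small}
Let $Q$ be a real polynomial in $d$ variables, of degree at most $D$ in each, with a coefficient of absolute value at least $1$. Let $1/N\leq\eta\leq1$. Then $|Q(a/N)|\geq(\eta/4)^{dD}$ for all but at most $2dD\eta N^d$ points $a\in\{0,\ldots,N-1\}^d$.
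\end{Lem}

\begin{proof}
First let $p$ be a polynomial in one variable, of degree at most $D$, with a coefficient of absolute value at least $\gamma>0$. Suppose that $|p|<\gamma(\eta/4)^D$ at $D+1$ points of $[0,1]$ whose mutual distances are at least $\eta$. The Lagrange basis polynomials for these points have coefficients bounded by $(2/\eta)^D$. So every coefficient of $p$ has absolute value less than $(D+1)2^{-D}\gamma\leq\gamma$, which is false. Hence the points $a/N$ at which $|p|<\gamma(\eta/4)^D$ are covered by $D$ half-open intervals of length $\eta$. There are at most $2D\eta N$ such points.

Now use induction on the number of variables. Write $Q=\sum_jQ_j(x_1,\ldots,x_{d-1})x_d^j$, and choose a $Q_j$ with a coefficient of absolute value at least $1$. For all but $2(d-1)D\eta N^{d-1}$ choices of $a_1,\ldots,a_{d-1}$, we have $|Q_j(a_1/N,\ldots,a_{d-1}/N)|\geq(\eta/4)^{(d-1)D}$. For each of these choices apply the one-variable case with $\gamma=(\eta/4)^{(d-1)D}$.
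\end{proof}

\begin{Lem}\label{lem:bad}
There is a constant $0<c\leq1$, depending only on $d$, such that for large $N$ and
\[
 R=\big\lfloor c\,(\log N/\log\log N)^{1/d}\big\rfloor\,,
\]
the number of bad points in $\{0,\ldots,N-1\}^d$ is $O(N^d/R)$.
\end{Lem}

\begin{proof}
Note that $R\leq\sqrt{\log N}$. There are $O(N^{3d/4})$ points with $|a|<N^{3/4}$, and we discard them. Let $a$ be one of the remaining bad points, put $\tau=a/|a|$, and choose $A$ with $\int_\Delta Q_At^{2a}g\,\dd t=0$. On $[0,1]^d$ the partial derivatives of $Q_A$ are bounded by $2R(r+1)$. Lemma \ref{lem:concentration} therefore gives
\[
 |Q_A(\tau)|\leq\frac1{h(a)}\int_\Delta|Q_A(t)-Q_A(\tau)|\,t^{2a}g(t)\,\dd t=O(R^dN^{-1/4})\,.
\]
Since $Q_A$ is homogeneous of degree at most $2dR$, and $|a|/N\leq d$, for large $N$ we get
\[
 |Q_A(a/N)|\leq d^{2dR}|Q_A(\tau)|<N^{-1/5}\,.
\]
Apply Lemma \ref{lem:small} with $D=2R$ and $\eta=4N^{-1/(10dR)}$, which lies in $[1/N,1]$ for large $N$. For a given $A$, the last inequality then holds for at most $16dR\,N^{d-1/(10dR)}$ points.

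The number of patterns is at most $R^{d(r+1)}=\exp(O(R^{d-1}\log R))$. Since $R^d\log R\leq c^d\log N$, this is at most $N^{1/(20dR)}$ if $c$ is small enough. So the number of remaining bad points is at most
\[
 16dR\,N^{d-1/(20dR)}\leq16dR\,N^d\exp\big(-\sqrt{\log N}/(20d)\big)=O(N^d/R)\,.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:count}]
We may assume that $N$ is large, and take $R$ as in Lemma \ref{lem:bad}. Let $S$ be the set of points to be counted. Consider the pairs $(a,\beta)$ with $a\in\{0,\ldots,N-1\}^d$, $\beta\in B$ and $a+\beta\in S$. A point of $S$ whose coordinates are all at least $R$ arises from $R^d$ such pairs. A good $a$ occurs in at most $\kappa^2r$ pairs by Lemma \ref{lem:box}, and a bad $a$ occurs in at most $R^d$. Hence
\[
 \big(|S|-dRN^{d-1}\big)R^d\leq\kappa^2rN^d+R^d\cdot O(N^d/R)\,.
\]
Since $r=O(R^{d-1})$, we obtain $|S|=O(\kappa^2N^d/R)$.
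\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:blocks}]
An MZV is determined by its block lengths. So only $O(N^{d-1})$ of the MZVs in question have a block of length at most $3$. By Lemma \ref{lem:families}, the others have the form $Z_u(a_1+1,\ldots,a_d+1)$ with $a\in\{0,\ldots,N-1\}^d$. Take $g$ and $n_u$ from Corollary \ref{cor:moments}. Such an MZV lies in $E$ exactly when $H(a)$ lies in $\pi^{-n_u}E$, which also has dimension $\kappa$. Now apply Proposition \ref{prop:count} for each of the $2^{d-1}$ choices of $u$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
By Lindemann's theorem we may take $K=\Qbar$. Choose $\zeta_1,\ldots,\zeta_n$ independently and uniformly among the MZVs with $d$ blocks and weight at most $N$, or among those in one family $Z_u$. In both cases the number of choices for each $\zeta_j$ has order $N^d$. If $1,\zeta_1,\ldots,\zeta_n$ are linearly dependent over $\Qbar$, then some $\zeta_j$ lies in the span of $1,\zeta_1,\ldots,\zeta_{j-1}$. This span has dimension at most $j$, and the bound in Theorem \ref{thm:blocks} is uniform in $E$. So the probability of a dependence is
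\[
 O\big(n^3(\log\log N/\log N)^{1/d}\big)\,,
\]
which tends to $0$. The case $n=1$ is the statement about transcendence.
\end{proof}

\section{Fixed Depth}

In this section we prove Theorem \ref{thm:depth}, so $d$ now denotes the depth. Write $[d]=\{1,\ldots,d\}$. For $k\in\Z^d$ and $\sigma\in S_d$, put $k^\sigma=(k_{\sigma(1)},\ldots,k_{\sigma(d)})$. For $I\subset[d]$, let $D(I)$ be the number of permutations in $S_d$ with no fixed point in $I$.

\begin{Prop}\label{prop:grid}
There are an integer $L=L(d)\geq2$, and for each even $q\geq2$ a number $k_0(d,q)\geq 2$, with the following property. Let $k\in\Z^d$ have all entries at least $k_0(d,q)$, and let $I=\{i:k_i\text{ is even}\}$. Suppose that $\Sigma\subset S_d$, and that
\[
 \zeta\big((k+q\beta)^\sigma\big)\in\Qbar\quad\text{for all $\sigma\in\Sigma$ and $\beta\in\{0,\ldots,L-1\}^d$.}
\]
Then $|\Sigma|\leq D(I)$.
\end{Prop}

\begin{proof}[Strategy of Proof]\let\qed\relax
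We collect these MZVs in a product of exponentials $\exp X(z)$, where $X$ is a polynomial map to a nilpotent Lie algebra. This product is the signature of a piecewise linear path in the sense of Chen \cite{Chen}. Its relation to nested sums is the one behind Hoffman's exponential \cite{Ho00}. A Vandermonde determinant removes the MZVs of lower depth.

We then apply a derivation of the field $\R$ which sends $\pi$ to $\pi$. It kills algebraic numbers, and its value on $\zeta(2n)$ is known. Its other values are unknown, but we can eliminate them by expanding at a zero of $X$ where the derivative of $X$ is surjective. What remains is a dimension count.
\end{proof}

\begin{Not}
For $J\subset[d]$, let $\Ass_J$ be the real vector space with basis the words in which each letter $y_i$, $i\in J$, occurs once and no other letter occurs. For $J\neq\emptyset$, let $\Lie_J\subset\Ass_J$ be the subspace of Lie polynomials. Put $W=\R^d$, and
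\[
 \mathcal A\coloneqq\bigoplus_{J}\Ass_J\otimes W^{\otimes J}\,,\qquad
 \g\coloneqq\bigoplus_{J\neq\emptyset}\g_J\,,\qquad\g_J\coloneqq\Lie_J\otimes W^{\otimes J}\,.
\]
We multiply components of $\mathcal A$ indexed by disjoint sets by concatenating the words and tensoring the factors $W$. All other products are zero. Then $\mathcal A$ is a finite dimensional associative algebra, and $\g$ is the nilpotent Lie algebra generated by the spaces $\g_i\coloneqq\g_{\{i\}}=y_i\otimes W$. All these objects are defined over $\Q$. The maps $\exp$ and $\log$ are polynomial, and $\exp\g$ is a closed subgroup of $\mathcal A^\times$.
\end{Not}

We recall two facts, for which see \cite{Re}:
\begin{itemize}
\item $\dim\Lie_J=(|J|-1)!$, and
\item (Poincar\'e--Birkhoff--Witt) averaging a product over all orders of its factors gives an isomorphism
\[
 \bigoplus_P\ \bigotimes_{J\in P}\Lie_J\;\cong\;\Ass_{[d]}\,,
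\]
where $P$ runs over the set partitions of $[d]$.
\end{itemize}
For a linear form $\mu$ on $\Ass_{[d]}$, write $\mu_P$ for its restriction to the summand indexed by $P$. The determinant is a linear form on $W^{\otimes[d]}$. We regard $\mu\otimes\det$ as a linear form on $\mathcal A$ which is zero on the components with $J\neq[d]$. For $Y=\sum_JY_J\in\g$, expanding the exponential gives
\begin{equation}\label{eqn:Pi}
 \Pi_\mu(Y)\coloneqq(\mu\otimes\det)(\exp Y)=\sum_P(\mu_P\otimes\det)\Big(\bigotimes_{J\in P}Y_J\Big)\,.
\end{equation}

\begin{Def}
A \emph{regular zero} of a polynomial map from a real vector space to $\g$ is a point where the map vanishes and its derivative is surjective.
\end{Def}

The next lemma is a simple case of the argument for Chow's theorem in control theory \cite{Chow}.

\begin{Lem}\label{lem:chow}
There is a finite sequence $i_1,\ldots,i_n\in[d]$ such that the map
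\[
 \Phi\colon\g_{i_1}\times\cdots\times\g_{i_n}\to\g\,,\qquad(Y_1,\ldots,Y_n)\mapsto\log(e^{Y_1}\cdots e^{Y_n})
\]
has a regular zero.
\end{Lem}

\begin{proof}
Let $\Gamma$ be the group generated by the sets $\exp\g_i$. Let $U\subset\g$ be the sum of the spaces $\gamma\g_i\gamma^{-1}$, for $\gamma\in\Gamma$ and $i\in[d]$. For $Y\in\g_i$ and $Y'\in U$ we have $e^YY'e^{-Y}=Y'+[Y,Y']$, so $[Y,Y']\in U$. Since $U$ contains every $\g_i$, it follows that $U=\g$.

Choose finitely many pairs $(\gamma,i)$ for which the spaces $\gamma\g_i\gamma^{-1}$ span $\g$. For each pair form the expression $\gamma\,e^0\,\gamma^{-1}$, with $0\in\g_i$, and with $\gamma$ and $\gamma^{-1}$ written as products of generators. Multiply all these expressions together. The product is $1$. Replacing one middle factor $e^0$ by $e^Y$ changes its logarithm to $\gamma Y\gamma^{-1}$. So this product gives a regular zero.
\end{proof}

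Put $M\coloneqq dn$ and $L\coloneqq2M+d$. These numbers depend only on $d$.

\begin{Not}
Let $q\geq2$ be even, and let $k\in\Z_{\geq2}^d$. For real variables $z=(z_{i,\beta})$, where $i\in[d]$ and $0\leq\beta<2M$, put
\[
 \varphi_i(x)\coloneqq\sum_{\beta=0}^{2M-1}z_{i,\beta}\,x^{k_i+q\beta}\,.
\]
For $m\geq1$ put $w_m\coloneqq(1,m^{-q},\ldots,m^{-(d-1)q})\in W$. Any $d$ of these vectors form a basis of $W$. Finally put
\begin{equation}\label{eqn:X}
 X(z)\coloneqq\log\prod_{m=1}^\infty\exp\Big(\sum_{i=1}^d\varphi_i(1/m)\,y_i\otimes w_m\Big)\,,
\end{equation}
with $m$ increasing from left to right. The product converges absolutely, and $X$ is a polynomial map to $\g$ of degree at most $d$.
\end{Not}

\begin{Lem}\label{lem:zero}
If all $k_i$ are large enough in terms of $d$ and $q$, then $X$ has a regular zero at which
\begin{equation}\label{eqn:nonzero}
 \sum_{m=1}^\infty m^{-1}\varphi_i'(1/m)\neq0\quad\text{for every $i\in[d]$.}
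\end{equation}
\end{Lem}

\begin{proof}
For $v=(v_{m,i})\in\R^{M\times d}$, put
\[
 X_\infty(v)\coloneqq\log\prod_{m=1}^M\exp\Big(\sum_{i=1}^dv_{m,i}\,y_i\otimes w_m\Big)\,.
\]
Divide $1,\ldots,M$ into $n$ runs of $d$ consecutive integers, and in the $j$-th run set $v_{m,i}=0$ for $i\neq i_j$. The $d$ factors in this run then commute. Their product is $e^{Y_j}$, where the remaining $v_{m,i_j}$ are the coordinates of $Y_j$ in a basis of $\g_{i_j}$. So the map $\Phi$ of Lemma \ref{lem:chow} is the restriction of $X_\infty$ to a subspace. Hence $X_\infty$ has a regular zero $v^0$.

Given $v$, define $z(v)$ by requiring
\[
 \varphi_i(1/m)=v_{m,i}\quad(1\leq m\leq M)\,,\qquad\varphi_i'(1)=1\,,\qquad\varphi_i'(1/m)=0\quad(2\leq m\leq M)\,.
\]
Write $\varphi_i(x)=x^{k_i}p_i(x^q)$, where $\deg p_i<2M$. The conditions prescribe $p_i$ and $p_i'$ at the $M$ points $m^{-q}$. By Hermite interpolation, $z(v)$ exists, is unique, and is an affine function of $v$.

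Let $v$ range over a bounded set. The prescribed values of $p_i$ and $p_i'$ are $O(k_iM^{k_i})$, with a constant independent of $k$. The same then holds for the coefficients of $p_i$. Therefore
\[
 \sum_{m>M}\big(|\varphi_i(1/m)|+m^{-1}|\varphi_i'(1/m)|\big)=O\Big(k_i^2\sum_{m>M}(M/m)^{k_i}\Big)\,,
\]
which tends to $0$ as $k_i\to\infty$. So, as $\min k_i\to\infty$, the sums in \eqref{eqn:nonzero} tend to $1$ and $X(z(v))$ tends to $X_\infty(v)$, uniformly on bounded sets.

The maps $v\mapsto X(z(v))$ are polynomials of degree at most $d$, so their coefficients converge to those of $X_\infty$. Apply the implicit function theorem, with these coefficients as parameters. Once $\min k_i$ is large, it gives a regular zero $v$ of the composite map close to $v^0$. Then $z(v)$ is a regular zero of $X$ satisfying \eqref{eqn:nonzero}.
\end{proof}

Let $k_0(d,q)$ be the bound given by this lemma. From now on we assume the hypotheses of Proposition \ref{prop:grid}. Let $\mu^\sigma$ be the linear form on $\Ass_{[d]}$ which takes the coefficient of $y_{\sigma(1)}\cdots y_{\sigma(d)}$. Let $\Lambda$ be the real span of the $\mu^\sigma$ with $\sigma\in\Sigma$, so that $\dim\Lambda=|\Sigma|$.

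Since $\pi$ is transcendental, it belongs to a transcendence basis of $\R$ over $\Q$. So there is a derivation $\delta\colon\R\to\R$ with $\delta\pi=\pi$. It vanishes on algebraic numbers. By Euler's formula, $\delta\zeta(s)=s\,\zeta(s)$ for even $s\geq2$. Write $X$ in a rational basis of $\g$, and apply $\delta$ to the coefficients of the resulting polynomials in $z$. This gives another polynomial map $\delta X$ with values in $\g$.

We write $\Pi_\mu'(Y;\xi)$ for the derivative of $\Pi_\mu$ at $Y$ in the direction $\xi$.

\begin{Lem}\label{lem:killed}
For every $\mu\in\Lambda$ and every $z$, we have $\Pi_\mu'\big(X(z);\delta X(z)\big)=0$.
\end{Lem}

\begin{proof}
By linearity we may take $\mu=\mu^\sigma$ with $\sigma\in\Sigma$. Expand the product in \eqref{eqn:X}, and let $m_i$ be the index of the factor which supplies the letter $y_i$. The word $y_{\sigma(1)}\cdots y_{\sigma(d)}$ requires $m_{\sigma(1)}\leq\cdots\leq m_{\sigma(d)}$. The determinant kills every term in which two of the $m_i$ are equal. So
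\[
 \Pi_\mu(X(z))=\sum_{m_{\sigma(1)}<\cdots<m_{\sigma(d)}}\det(w_{m_1},\ldots,w_{m_d})\prod_{i=1}^d\varphi_i(1/m_i)\,.
\]
The coefficients of this polynomial in $z$ are integer combinations of the numbers $\zeta((k+q\beta)^\sigma)$ with $\beta\in\{0,\ldots,L-1\}^d$. They are algebraic, so $\delta$ kills them. On the other hand $\Pi_\mu$ has rational coefficients. By the Leibniz rule, applying $\delta$ to the coefficients of $\Pi_\mu(X(z))$ gives $\Pi_\mu'(X(z);\delta X(z))$.
\end{proof}

\begin{Lem}\label{lem:singleton}
Let $\mu\in\Lambda$ be non-zero. Among the partitions with $\mu_P\neq0$, let $P$ have the fewest parts. Then $P$ has no part $\{i\}$ with $i\in I$.
\end{Lem}

\begin{proof}
Let $z^0$ be the regular zero from Lemma \ref{lem:zero}, and write $\delta X(z^0)=\sum_J\xi_J$ with $\xi_J\in\g_J$. The component of $X(z)$ in $\g_i$ is $\sum_m\varphi_i(1/m)\,y_i\otimes w_m$. Its first coordinate is $\sum_\beta z_{i,\beta}\,\zeta(k_i+q\beta)$. For $i\in I$ all the arguments $k_i+q\beta$ are even. So the first coordinate of $\xi_{\{i\}}$ is
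\[
 \sum_\beta z^0_{i,\beta}\,(k_i+q\beta)\,\zeta(k_i+q\beta)=\sum_mm^{-1}\varphi_i'(1/m)\neq0\,.
\]
Thus $\xi_{\{i\}}\neq0$ for $i\in I$.

Let $p$ be the number of parts of $P$, and let $Y\in\g$ be arbitrary. Since $z^0$ is a regular zero, there is a $z^1$ with $X(z^0+\epsilon z^1)=\epsilon Y+O(\epsilon^2)$ as $\epsilon\to0$. Substitute $z=z^0+\epsilon z^1$ in Lemma \ref{lem:killed}, and take the coefficient of $\epsilon^{p-1}$. By \eqref{eqn:Pi} and the minimality of $p$, this gives
\[
 \sum_{|P'|=p}\ \sum_{J_0\in P'}(\mu_{P'}\otimes\det)\Big(\xi_{J_0}\otimes\bigotimes_{J\in P',\,J\neq J_0}Y_J\Big)=0\,.
\]

Suppose that $\{i\}\in P$ with $i\in I$. Take $Y_J=0$ unless $J$ is one of the other $p-1$ parts of $P$. Only the term with $P'=P$ and $J_0=\{i\}$ survives. As the remaining $Y_J$ are arbitrary, the contraction of $\mu_P\otimes\det$ with $\xi_{\{i\}}$ is zero. But $\xi_{\{i\}}=y_i\otimes w$ with $w\neq0$. So this contraction is the tensor product of two non-zero forms: the contraction of $\mu_P$ with $y_i$, which spans $\Lie_{\{i\}}$, and the determinant with $w$ in its $i$-th place. This is a contradiction.
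\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:grid}]
Let $\mathcal P$ be the set of partitions of $[d]$ with no part $\{i\}$, $i\in I$. By Lemma \ref{lem:singleton}, the linear map $\mu\mapsto(\mu_P)_{P\in\mathcal P}$ is injective on $\Lambda$. Hence
\[
 |\Sigma|\leq\sum_{P\in\mathcal P}\ \prod_{J\in P}(|J|-1)!\,.
\]
The product counts the permutations whose orbits are the parts of $P$. So the right side is $D(I)$.
\end{proof}

To pass from grids to densities we use the multidimensional Szemer\'edi theorem.

\begin{Thm}[Furstenberg--Katznelson, \cite{FK}]\label{thm:FK}
For all $d$, $L$ and $\theta>0$ there is an $R$ such that every subset of $\{1,\ldots,R\}^d$ with at least $\theta R^d$ elements contains a set $k+q\{0,\ldots,L-1\}^d$ with $1\leq q\leq R$.
\end{Thm}

\begin{proof}[Proof of Theorem \ref{thm:depth}]
Only $O(N^{d-1})$ of the MZVs in question have an argument equal to $1$, so we may ignore these. For $k\in\Z_{\geq2}^d$, put
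\[
 \Sigma(k)\coloneqq\{\sigma\in S_d:\zeta(k^\sigma)\in\Qbar\}\,,\qquad I(k)\coloneqq\{i:k_i\text{ is even}\}\,.
\]
Fix $\Sigma$ and $I$ with $|\Sigma|>D(I)$, and let $T$ be the set of $k$ with $\Sigma(k)=\Sigma$ and $I(k)=I$. We claim that $T$ has density zero.

Given $\theta>0$, take $R$ from Theorem \ref{thm:FK}. If a grid $k+q\{0,\ldots,L-1\}^d$ lies in $T$, then $q$ is even, because all points of $T$ have the same parities. By Proposition \ref{prop:grid}, some $k_i$ is then less than $k_0(d,q)$. Now consider a box of side $R$ in which all coordinates exceed $k_0(d,q)$ for every even $q\leq R$. It must contain fewer than $\theta R^d$ points of $T$. Tiling by boxes shows that $T$ has upper density at most $\theta$ in $\Z_{>0}^d$. As $\theta$ was arbitrary, the claim follows.

There are finitely many pairs $(\Sigma,I)$. So $|\Sigma(k)|\leq D(I(k))$ for all but $o(N^d)$ of the $k\in\Z_{\geq2}^d$ of weight at most $N$. The set of all $k\in\Z_{\geq2}^d$ of weight at most $N$ is invariant under $S_d$, so the proportion of algebraic values on it is the average of $|\Sigma(k)|/d!$. Each set $I$ occurs with asymptotic frequency $2^{-d}$. Up to $o(1)$, the proportion of algebraic values is therefore at most
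\[
 \frac1{2^d\,d!}\sum_{I\subset[d]}D(I)
 =\frac1{2^d\,d!}\sum_{I\subset[d]}\ \sum_{J\subset I}(-1)^{|J|}(d-|J|)!
 =\sum_{j=0}^d\frac{(-1/2)^j}{j!}\,,
\]
by inclusion--exclusion. For $d\geq1$ this alternating sum is largest at $d=2$, where it equals $5/8$.

Restricting to the $k$ with $I(k)=[d]$ gives instead the bound $D([d])/d!=\sum_{j=0}^d(-1)^j/j!$, which proves the second statement.
\end{proof}

\end{document}
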